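\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}

\title{A polynomial bound for the induced $C_4$ removal lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every $n$-vertex graph that is $\eps$-far from being induced $C_4$-free contains $\Omega(\eps^{44}n^4)$ induced copies of $C_4$. The best previous bound, due to Gishboliner and Shapira, was $n^4/2^{(1/\eps)^{O(1)}}$. Our result proves their conjecture, answers a question of Alon and Fox, and completes the classification of the graphs whose induced removal lemma has polynomial bounds. We also show that a sample of $O(\eps^{-14}\log(1/\eps))$ vertices estimates the edit distance to induced $C_4$-freeness within $\eps n^2$.
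\end{abstract}

\section{Introduction}

An $n$-vertex graph is \emph{$\eps$-far} from a property if at least $\eps n^2$ edges must be added or deleted to make it satisfy the property. The induced removal lemma of Alon, Fischer, Krivelevich and Szegedy \cite{AFKS} states that a graph which is $\eps$-far from being induced $H$-free contains at least $\delta_H(\eps)n^{|V(H)|}$ induced copies of $H$, where $\delta_H(\eps)>0$. For general $H$, Conlon and Fox \cite{CF12} proved a tower-type bound on $1/\delta_H(\eps)$.

\subsection{Previous results}

Alon \cite{Alon} asked for which $H$ one can take $\delta_H(\eps)$ polynomial in $\eps$. Write $P_j$ for the path on $j$ vertices. Alon and Shapira \cite{AS} showed that, for $H$ with at least two vertices, this is impossible unless $H$ or its complement is one of $P_2,P_3,P_4,C_4$. Polynomial bounds hold for $P_2$ and $P_3$ \cite{AS}, and Alon and Fox \cite{AF} proved one for $P_4$. This left only $C_4$ and its complement, a problem raised by Alon and Fox \cite{AF} and by Conlon and Fox \cite{CF13}.

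Gishboliner and Shapira \cite[Theorem 1.1]{GS} proved that
\[
\delta_{C_4}(\eps)\ge 2^{-(1/\eps)^{O(1)}}
\]
and conjectured a polynomial bound. To our knowledge their bound has not been improved. For the smaller class of chordal graphs, polynomial bounds were obtained by de Joannis de Verclos \cite{dV} for testing and by Fiat and Ron \cite{FR} for distance estimation. Both proofs use the tree representation of chordal graphs, which is not available for induced $C_4$-free graphs. See \cite{survey} for a survey of the area.

\subsection{New results}

We prove the conjecture. All logarithms are natural.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that for every $\eps\in(0,1)$, every $n$-vertex graph that is $\eps$-far from being induced $C_4$-free contains at least
\[
\frac{c\,\eps^{43}}{\log^3(2/\eps)}\,n^4
\]
induced copies of $C_4$. Moreover, a random sample of $O(\eps^{-14}\log(2/\eps))$ vertices of such a graph contains an induced $C_4$ with probability at least $2/3$.
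\end{theorem}

Together with \cite{AS,AF} and complementation, this completes the classification.

\begin{corollary}
Let $H$ have at least two vertices. The induced $H$ removal lemma has polynomial bounds if and only if $H$ or its complement is one of $P_2,P_3,P_4,C_4$.
\end{corollary}

We deduce Theorem \ref{thm:main} from a result on estimating the edit distance. Let $\ed(G)$ be the least number of edge additions and deletions that make $G$ induced $C_4$-free. Choose $v_1,\dots,v_q\in V(G)$ independently and uniformly. Let $G_q$ be the graph on $[q]=\{1,\dots,q\}$ in which distinct $i,j$ are adjacent when $v_i=v_j$ or $v_iv_j\in E(G)$.

\begin{theorem}\label{thm:estimate}
There is an absolute constant $C$ such that for every $\eps\in(0,1)$, every integer $q\ge C\eps^{-14}\log(2/\eps)$ and every $n$-vertex graph $G$,
\[
\Pr\left[\ \left|\frac{\ed(G_q)}{q(q-1)}-\frac{\ed(G)}{n^2}\right|>\eps\right]\le 2e^{-\eps^2q/16}.
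\]
\end{theorem}

A general passage from testing to distance estimation is the subject of the recent preprint \cite{TE}. We do not use it. Apart from basic properties of entropy and the inequalities of Pinsker and McDiarmid, our proofs are self-contained.

\subsection{Outline and sources of ideas}

As in \cite{GS}, we split an induced $C_4$-free graph into $k=\mathrm{poly}(1/\eps)$ cliques and a remainder whose vertices can be made simplicial. Between two cliques the neighbourhoods are nested, so each pair of cliques can be approximated by a union of a few complete bipartite graphs. The difficulty is that approximating all pairs at once creates new induced four-cycles. Restoring edges to destroy them can create more, and it is not clear that the process stops while the graph is still simple.

Our main new step shows that it does. We take an edge-minimal induced $C_4$-free graph between the approximation and the original graph. In it, every neighbourhood in a given clique is a union of sets from one list of $O(k^2)$ sets (Lemma \ref{lem:simplify}). The reason is that only one configuration, which we call a \emph{fork}, can force a new set onto the list, and forks produce few distinct sets (Lemma \ref{lem:fork}).

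It follows that every induced $C_4$-free graph is close to one described by a template, where both the number of templates and the number of labels in a template are $2^{\mathrm{poly}(1/\eps)}$ (Theorem \ref{thm:structure}). A sampling argument then needs a number of vertices that is polynomial in the \emph{logarithms} of these two quantities. This last strategy was used for chordal graphs in \cite{dV,FR}. Our sampling lemma is a variant of the subsampling theorem of Barak, Hardt, Holenstein and Steurer \cite{BHHS}. We prove it by the entropy conditioning argument known as correlation rounding (see Raghavendra and Tan \cite{RT}).

\section{Preliminaries}

From now on, \emph{$C_4$-free} means induced $C_4$-free. We write $u\sim v$ if $uv$ is an edge \textbf{or $u=v$}. A \emph{square} is a sequence $(a,b,c,d)$ of vertices, not necessarily distinct, with $a\sim b\sim c\sim d\sim a$. A graph is $C_4$-free if and only if
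\begin{equation}\label{eq:square}
\text{every square $(a,b,c,d)$ satisfies $a\sim c$ or $b\sim d$,}
\end{equation}
since this condition is automatic for squares with a repeated vertex. In particular, in a $C_4$-free graph the common neighbours of two vertices $u\not\sim v$ form a clique.

Cliques may be empty, and a union of no sets is empty. We put
\[
N[v]=\{u:u\sim v\},\qquad N[U]=\bigcup_{u\in U}N[u],\qquad N_X(v)=N[v]\cap X .
\]
Thus $N_X(v)=X$ when $X$ is a clique containing $v$. A set $P$ is \emph{complete} to a set $Q$ if $u\sim v$ for all $u\in P$ and $v\in Q$. Two sets are \emph{comparable} if one contains the other. A graph $F$ is a \emph{blow-up} of a graph $T$ if there is a map $f:V(F)\to V(T)$, not necessarily onto, with $u\sim v\iff f(u)\sim f(v)$. By \eqref{eq:square}, a blow-up of a $C_4$-free graph is $C_4$-free.

\begin{lemma}\label{lem:basic}
Let $X$ be a clique in a $C_4$-free graph.
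\begin{enumerate}
\item[(a)] If $u\sim v$, then $N_X(u)$ and $N_X(v)$ are comparable.
\item[(b)] If $z\sim y\sim w$ and $z\not\sim w$, then $N_X(z)\cap N_X(w)\subseteq N_X(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x\in N_X(u)\setminus N_X(v)$ and $x'\in N_X(v)\setminus N_X(u)$, then the square $(u,x,x',v)$ violates \eqref{eq:square}.
(b) For $x\in N_X(z)\cap N_X(w)$, apply \eqref{eq:square} to the square $(x,z,y,w)$.
\end{proof}

The next two lemmas are known. The first is an argument from \cite[Lemma 4.1]{GS}, and the second goes back to Farber \cite{Farber}.

\begin{lemma}\label{lem:nearclique}
A $C_4$-free graph with at most $b$ non-edges has a clique containing all but at most $\sqrt{8b}$ of its vertices.
\end{lemma}

\begin{proof}
Take a maximal family of pairwise disjoint non-edges, of size $r$ say. By \eqref{eq:square} there is a further non-edge between any two of them, so $b\ge r+\binom r2\ge r^2/2$. Deleting their $2r\le\sqrt{8b}$ endpoints leaves a clique.
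\end{proof}

\begin{lemma}\label{lem:maxcliques}
A $C_4$-free graph $T$ with $t\ge1$ vertices has at most $1+\binom t2$ maximal cliques.
\end{lemma}

\begin{proof}
We use induction, the case $t=1$ being trivial. Fix a vertex $v$. The map $K\mapsto K\setminus\{v\}$ is injective on the maximal cliques of $T$. Suppose that $K\setminus\{v\}$ is not a maximal clique of $T-v$. Then $v\in K$, and some $u\not\sim v$ is adjacent to all of $K\setminus\{v\}$. The clique $\{v\}\cup(N[u]\cap N[v])$ contains $K$, so it equals $K$. Hence there are at most $t-1$ such $K$.
\end{proof}

\section{Forks}

Let $X$ be a clique in a $C_4$-free graph. An \emph{$X$-fork with centre $y$} is a triple of vertices $(y,z,w)$ such that
\[
z\sim y\sim w,\qquad z\not\sim w,\qquad N_X(z)\not\subseteq N_X(y),\qquad N_X(w)\not\subseteq N_X(y).
\]
By Lemma \ref{lem:basic}(a), $N_X(y)$ is then a proper subset of both $N_X(z)$ and $N_X(w)$. With Lemma \ref{lem:basic}(b) this gives
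\begin{equation}\label{eq:fork}
N_X(y)=N_X(z)\cap N_X(w),\qquad\text{and $N_X(z)$, $N_X(w)$ are incomparable.}
\end{equation}

\begin{lemma}\label{lem:fork}
Let $X$ and $Y$ be cliques in a $C_4$-free graph whose vertex set is a union of $k$ cliques. As $y$ ranges over the centres of $X$-forks that lie in $Y$, the set $N_X(y)$ takes at most $2k+1$ values.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(a), the values form a chain $A_1\subsetneq\dots\subsetneq A_\ell$. For each $t$ choose an $X$-fork $(y_t,z_t,w_t)$ with $y_t\in Y$ and $N_X(y_t)=A_t$.

\medskip\noindent\textbf{Step 1.} \emph{If $v\in\{z_t,w_t\}$ and $v\sim y_r$ for some $r<t$, then $v\sim y_s$ for all $s\ge r$.}

Choose $x\in A_{r+1}\setminus A_r$. Then $x\in A_t\subseteq N_X(v)$. For $s>r$ we also have $x\in A_s$, so $(v,y_r,y_s,x)$ is a square. Since $y_r\not\sim x$, we get $v\sim y_s$.

\medskip\noindent\textbf{Step 2.} \emph{For each $t<\ell$ there is $v_t\in\{z_t,w_t\}$ such that}
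\[
\text{(i)}\quad v_t\not\sim y_r\ \text{ for all } r<t,\qquad\qquad\text{(ii)}\quad A_{t+1}\not\subseteq N_X(v_t).
\]

By \eqref{eq:fork}, at least one of $z_t,w_t$ satisfies (ii). Suppose first that both do. If both failed (i), then $t\geq 2$ and $z_t\sim y_{t-1}\sim w_t$ by Step 1. Lemma \ref{lem:basic}(b) and \eqref{eq:fork} would then give $A_t\subseteq A_{t-1}$, which is false. So one of them satisfies both conditions.

Otherwise we may assume that $w_t$ satisfies (ii) and that $A_{t+1}\subseteq N_X(z_t)$. By \eqref{eq:fork} we have $N_X(w_t)\not\subseteq N_X(z_t)$, and therefore $N_X(w_t)\not\subseteq A_{t+1}$. Thus $N_X(w_t)$ and $A_{t+1}$ are incomparable, and $w_t\not\sim y_{t+1}$ by Lemma \ref{lem:basic}(a). By Step 1, $w_t$ satisfies (i).

\medskip\noindent\textbf{Step 3.} \emph{There are no $r<s<t<\ell$ for which $v_r,v_s,v_t$ lie in one clique.}

Suppose there are. Then $(y_r,v_r,v_s,y_s)$ is a square, and $y_r\not\sim v_s$ by (i). Hence $v_r\sim y_s$. Now $y_s\sim v_r\sim v_t$, and $y_s\not\sim v_t$ by (i). Since $A_s\subseteq A_t\subseteq N_X(v_t)$, Lemma \ref{lem:basic}(b) gives
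\[
A_{r+1}\subseteq A_s=N_X(y_s)\cap N_X(v_t)\subseteq N_X(v_r).
\]
This contradicts (ii) for $v_r$.

\medskip
By Step 3, each of the $k$ cliques contains $v_t$ for at most two indices $t$. So $\ell-1\le 2k$.
\end{proof}

\section{Simplifying a graph covered by few cliques}

Call a graph $F$ \emph{$k$-simple} if it is $C_4$-free and its vertex set has a partition into cliques $X_1,\dots,X_k$ with the following property. For each $i$ there is a family $\cA_i$ of at most $3k^2$ subsets of $X_i$ such that
\begin{equation}\label{eq:simple}
\text{for every $v\in V(F)$, the set $N_{X_i}(v)$ is a union of members of $\cA_i$.}
\end{equation}

\begin{lemma}\label{lem:simplify}
Let $H$ be a $C_4$-free graph on at most $n$ vertices whose vertex set is partitioned into cliques $X_1,\dots,X_k$. Then $H$ can be made $k$-simple by deleting at most $n^2/(2k)$ edges.
\end{lemma}

\begin{proof}
\emph{A first approximation.} Fix $i<j$. For $a\in[k]$ define, in $H$,
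\[
P_a=\{x\in X_i:|N_{X_j}(x)|\ge a|X_j|/k\},\qquad Q_a=\{y\in X_j:P_a\subseteq N_{X_i}(y)\}.
\]
Then $P_a$ is complete to $Q_a$. The sets $N_{X_j}(x)$, $x\in X_i$, form a chain by Lemma \ref{lem:basic}(a), so $|Q_a|\ge a|X_j|/k$. Between $X_i$ and $X_j$, keep only the edges in $\bigcup_{a}P_a\times Q_a$. Given $x\in X_i$, let $a\in\{0,\dots,k\}$ be largest with $|N_{X_j}(x)|\ge a|X_j|/k$. Then $x$ had at most $(a+1)|X_j|/k$ neighbours in $X_j$ and keeps at least $a|X_j|/k$. So we lose at most $|X_i||X_j|/k$ edges.

Do this for all $i<j$, keep all edges inside each $X_i$, and call the resulting graph $F_0$. It misses at most $n^2/(2k)$ edges of $H$, but it need not be $C_4$-free. Let $\cC_i$ consist of $X_i$ and, for each $j\ne i$, the $k$ subsets of $X_i$ just defined for the pair $\{i,j\}$. Then $|\cC_i|\le 1+k(k-1)\le k^2$, and
\begin{equation}\label{eq:coarse}
\text{in $F_0$, every set $N_{X_i}(v)$ is a union of members of $\cC_i$.}
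\end{equation}

\emph{A minimal completion.} Among all $C_4$-free graphs $F$ with $F_0\subseteq F\subseteq H$, choose one with the fewest edges. There is at least one such graph, namely $H$. For the rest of the proof, adjacency, neighbourhoods and forks refer to $F$. Put
\[
\cA_i=\cC_i\cup\{N_{X_i}(y): y\text{ is the centre of an $X_i$-fork}\}.
\]
The centre of an $X_i$-fork cannot lie in $X_i$. So Lemma \ref{lem:fork}, applied in $F$, gives
\[
|\cA_i|\le k^2+(k-1)(2k+1)\le3k^2 .
\]

It remains to prove \eqref{eq:simple}. Fix $i$, write $X=X_i$, and fix $x\in X$. Let
\[
S=\{v\in V(F):\ x\in A\subseteq N_X(v)\text{ for some }A\in\cA_i\}.
\]
It suffices to show that $N[x]\subseteq S$. By \eqref{eq:coarse} and $F_0\subseteq F$, the set $S$ contains $x$ and all its neighbours in $F_0$. We claim that
\begin{equation}\label{eq:closed}
\text{if $z,w\in S$, \ $z\not\sim w$ \ and \ $z\sim y\sim w$, \ then $y\in S$.}
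\end{equation}
If $N_X(y)$ contains $N_X(z)$ or $N_X(w)$, this follows from the definition of $S$. Otherwise $(y,z,w)$ is an $X$-fork. Then $N_X(y)\in\cA_i$, and $x\in N_X(z)\cap N_X(w)=N_X(y)$. So again $y\in S$.

Let $F'$ be obtained from $F$ by deleting all edges $xv$ with $v\notin S$. Then $F_0\subseteq F'$. Suppose that $F'$ has an induced $C_4$. As $F$ is $C_4$-free, one of its diagonals is a deleted edge $xy$, so $y\notin S$. Its other two vertices $z,w$ are neighbours of $x$ in $F'$, so they lie in $S$. The graphs $F$ and $F'$ agree on $\{y,z,w\}$, so $z\sim y\sim w$ and $z\not\sim w$. This contradicts \eqref{eq:closed}. Hence $F'$ is $C_4$-free. By minimality $F'=F$, which means that $N[x]\subseteq S$.
\end{proof}

\section{Templates}

A $k$-simple graph may have exponentially many (in $k$) distinct neighbourhoods. Listing which of them occur would give doubly exponentially many possibilities. The next lemma avoids this by recording only the relations between pairwise intersections of members of the families $\cA_i$.

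\begin{lemma}\label{lem:templates}
For every $k\ge2$ there is a family $\cT_k$ of at most $\exp(O(k^6\log k))$ nonempty $C_4$-free graphs, each with at most $k2^{3k^2}$ vertices, such that every $k$-simple graph is a blow-up of a member of $\cT_k$.
\end{lemma}

\begin{proof}
Put $m=3k^2$ and
\[
\Omega_i=\{i\}\times[m]\times[m],\qquad D_i=\{(i,a,a):a\in[m]\},\qquad \Omega=\Omega_1\cup\dots\cup\Omega_k .
\]
Let $\cG$ be the set of $C_4$-free graphs on $\Omega$ in which each $\Omega_i$ is a clique.

\medskip\emph{The size of $\cG$.} A graph in $\cG$ is determined by the numbers $d_j(p)=|N_{\Omega_j}(p)|$ for $p\in\Omega$ and $j\in[k]$. To see this, let $p\in\Omega_i$ and $p'\in\Omega_j$ with $i\ne j$, and put $B=\{p''\in\Omega_j:d_i(p'')\ge d_i(p')\}$. By Lemma \ref{lem:basic}(a), $N_{\Omega_j}(p)\supseteq B$ if $p\sim p'$, and $N_{\Omega_j}(p)\subseteq B\setminus\{p'\}$ otherwise. So $p\sim p'$ if and only if $d_j(p)\ge|B|$. Therefore
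\[
|\cG|\le(m^2+1)^{k^2m^2}=\exp(O(k^6\log k)).
\]

\emph{The family $\cT_k$.} Fix $\Gamma\in\cG$. Call a set $U$ \emph{admissible} if it is a nonempty subset of some $D_i$ and for all $u,u'\in U$ there is $p\in\Omega$ with
\begin{equation}\label{eq:admissible}
N[u]\cup N[u']\subseteq N[p]\subseteq N[U]\qquad\text{in }\Gamma .
\end{equation}
Singletons in $D_i$ are admissible. Let $\Gamma^*$ be the graph whose vertices are the admissible sets, with $U\sim U'$ if $u\sim u'$ for some $u\in U$ and $u'\in U'$. It has at most $k2^m$ vertices.

We check that $\Gamma^*$ is $C_4$-free. Let $(U_1,U_2,U_3,U_4)$ be a square. Choose $u_t^-,u_t^+\in U_t$ with $u_t^+\sim u_{t+1}^-$, where indices are taken modulo $4$. Choose $p_t$ as in \eqref{eq:admissible} for $u_t^-,u_t^+\in U_t$. Then $u_{t+1}^-\in N[u_t^+]\subseteq N[p_t]$, and hence $p_t\in N[u_{t+1}^-]\subseteq N[p_{t+1}]$. So $(p_1,p_2,p_3,p_4)$ is a square in $\Gamma$, and by symmetry we may assume $p_1\sim p_3$. Since $N[p_1]\subseteq N[U_1]$, some $u\in U_1$ satisfies $u\sim p_3$. Then $u\in N[p_3]\subseteq N[U_3]$, so $U_1\sim U_3$, as required.

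Let $\cT_k=\{\Gamma^*:\Gamma\in\cG\}$.

\medskip\emph{Every $k$-simple graph is represented.} Let $F$ be $k$-simple, with cliques $X_i$ and families $\cA_i$. List $\cA_i$ as $A_{i,1},\dots,A_{i,m}$, padding with empty sets. For $p=(i,a,b)$ put $S_p=A_{i,a}\cap A_{i,b}$. Define $\Gamma$ on $\Omega$ by letting $p\sim p'$ when $S_p$ is complete to $S_{p'}$ in $F$. Each $\Omega_i$ is a clique.

Suppose that a square $(p_1,p_2,p_3,p_4)$ of $\Gamma$ violates \eqref{eq:square}. Then there are $x_t\in S_{p_t}$ with $x_1\not\sim x_3$ and $x_2\not\sim x_4$, and $(x_1,x_2,x_3,x_4)$ is a square violating \eqref{eq:square} in $F$. This is impossible, so $\Gamma\in\cG$.

For $x\in X_i$ let $U_x=\{(i,a,a):x\in A_{i,a}\}$. It is nonempty by \eqref{eq:simple} with $v=x$. We claim that, in $\Gamma$,
\begin{equation}\label{eq:NU}
N[U_x]=\{p\in\Omega:\ \{x\}\text{ is complete to }S_p\text{ in }F\}.
\end{equation}
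The inclusion $\subseteq$ is immediate. Conversely, let $\{x\}$ be complete to $S_p$. If $S_p$ is empty, then $p\sim u$ for every $u\in U_x$. Otherwise $S_p$ is a nonempty clique, so by Lemma \ref{lem:basic}(a) some $y\in S_p$ satisfies $N_{X_i}(y)\subseteq N_{X_i}(y')$ for all $y'\in S_p$. By \eqref{eq:simple} there is $a$ with $x\in A_{i,a}\subseteq N_{X_i}(y)$. Then $(i,a,a)\in U_x$ and $(i,a,a)\sim p$. This proves \eqref{eq:NU}.

The set $U_x$ is admissible. Indeed, for $u=(i,a,a)$ and $u'=(i,b,b)$ in $U_x$, take $p=(i,a,b)$. The first inclusion in \eqref{eq:admissible} holds because $S_p=S_u\cap S_{u'}$. The second follows from $x\in S_p$ and \eqref{eq:NU}.

Finally, let $x\in X_i$ and $y\in X_j$. By \eqref{eq:NU}, $U_x\sim U_y$ if and only if $y\in A_{j,b}\subseteq N_{X_j}(x)$ for some $b$. By \eqref{eq:simple}, this holds if and only if $x\sim y$. So the map $x\mapsto U_x$ shows that $F$ is a blow-up of $\Gamma^*$.
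\end{proof}

We now treat arbitrary $C_4$-free graphs. For $T\in\cT_k$, let $\Sigma(T)$ be the disjoint union of $V(T)$, whose elements we call \emph{vertex labels}, and the set of maximal cliques of $T$, whose elements we call \emph{clique labels}. By Lemmas \ref{lem:maxcliques} and \ref{lem:templates},
\begin{equation}\label{eq:alphabet}
\log|\Sigma(T)|=O(k^2).
\end{equation}
A graph on a set $V$ \emph{fits} $T$ if there is a map $f:V\to\Sigma(T)$ such that every pair of distinct vertices $u,v$ obeys the following rules.
\begin{enumerate}
\item[(R1)] If $f(u)$ and $f(v)$ are vertex labels, then $uv$ is an edge if and only if $f(u)\sim f(v)$.
\item[(R2)] If $f(u)$ and $f(v)$ are clique labels, then $uv$ is not an edge.
\item[(R3)] If $f(u)$ is a vertex label, $f(v)$ is a clique label and $f(u)\notin f(v)$, then $uv$ is not an edge.
\end{enumerate}
There is no condition when $f(u)$ is a vertex label belonging to the clique label $f(v)$.

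\emph{Every graph that fits $T$ is $C_4$-free.} Indeed, the neighbourhood of a vertex with a clique label is a clique, so that vertex lies in no induced $C_4$. The other vertices induce a blow-up of $T$.

\begin{theorem}\label{thm:structure}
Let $k\ge2$. Every $n$-vertex $C_4$-free graph $H$ can be made to fit some $T\in\cT_k$ by deleting at most $6n^2/\sqrt k$ edges.
\end{theorem}

\begin{proof}
For $i=1,\dots,k$, let $X_i$ be a largest clique of $H-(X_1\cup\dots\cup X_{i-1})$. Put $X=X_1\cup\dots\cup X_k$ and $R=V(H)\setminus X$. Every clique in $R$ has size at most $|X_k|\le n/k$.

For $v\in R$, let $b(v)$ be the number of non-edges of $H$ among the neighbours of $v$. The common neighbours of the ends of a non-edge form a clique, so at most $n/k$ of them lie in $R$. Hence $\sum_{v\in R}b(v)\le n^3/(2k)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bv}
\sum_{v\in R}\sqrt{8b(v)}\le\frac{2n^2}{\sqrt k}.
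\end{equation}
We delete three sets of edges.

\emph{Inside $X$.} By Lemma \ref{lem:simplify}, deleting at most $n^2/(2k)$ edges turns $H[X]$ into a $k$-simple graph $F$. By Lemma \ref{lem:templates}, $F$ is a blow-up of some $T\in\cT_k$, through a map $f:X\to V(T)$.

\emph{Inside $R$.} Delete all edges. By Lemma \ref{lem:nearclique}, each $v\in R$ has at most $n/k+\sqrt{8b(v)}$ neighbours in $R$. By \eqref{eq:bv}, we delete at most $n^2/(2k)+n^2/\sqrt k$ edges.

\emph{Between $R$ and $X$.} For $v\in R$, the $H$-neighbours of $v$ in $X$ induce a $C_4$-free subgraph of $F$ with at most $b(v)+n^2/(2k)$ non-edges. By Lemma \ref{lem:nearclique}, all but at most $\sqrt{8b(v)}+2n/\sqrt k$ of them form a clique $K_v$ of $F$. Delete the edges from $v$ to $X\setminus K_v$. By \eqref{eq:bv}, we delete at most $4n^2/\sqrt k$ edges.

In total we have deleted at most $n^2/k+5n^2/\sqrt k\le6n^2/\sqrt k$ edges. For $v\in R$, the set $f(K_v)$ is a clique of $T$. Let $f(v)$ be a maximal clique containing it. The remaining graph obeys (R1)--(R3) with this map $f$.
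\end{proof}

\section{Sampling with many labels}

We use two standard inequalities. \emph{Pinsker's inequality} (see \cite{CT}) states that $\dtv(\mu,\nu)\le\sqrt{D(\mu\|\nu)/2}$, where $\dtv$ is total variation distance and $D$ is relative entropy. \emph{McDiarmid's inequality} \cite{McD} concerns a function $g$ of $q$ independent variables that changes by at most $\lambda$ when one variable is changed. It states that for $\eta>0$, each of the events $g\ge\E g+\eta$ and $g\le\E g-\eta$ has probability at most $\exp(-2\eta^2/(q\lambda^2))$. We write $\Ent$ for Shannon entropy.

Let $V$ and $\Sigma$ be nonempty finite sets, with $|V|=n$. Let $\phi:(V\times\Sigma)^2\to[0,1]$ be a cost function with $\phi((u,\alpha),(v,\beta))=0$ whenever $u=v$. For $\mathbf v=(v_1,\dots,v_q)\in V^q$, define
\begin{align*}
\opt(\phi)&=\min_{f:V\to\Sigma}\ \frac1{n^2}\sum_{u,v\in V}\phi\big((u,f(u)),(v,f(v))\big),\\
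\opt(\phi,\mathbf v)&=\min_{\alpha\in\Sigma^q}\ \frac1{q(q-1)}\sum_{i\ne j}\phi\big((v_i,\alpha_i),(v_j,\alpha_j)\big).
\end{align*}
Both sums are over ordered pairs.

\begin{lemma}\label{lem:sampling}
Let $q\ge4$, let $L=\log|\Sigma|$, and let $\mathbf v$ be uniform in $V^q$. For every $\eta>0$,
\[
\Pr\Big[\opt(\phi,\mathbf v)\le\opt(\phi)-4\sqrt L\,q^{-1/4}-\eta\Big]\le e^{-\eta^2q/2}.
\]
\end{lemma}

\begin{proof}
Changing one $v_i$ changes $\opt(\phi,\mathbf v)$ by at most $2/q$. By McDiarmid's inequality, it is enough to prove
\begin{equation}\label{eq:mean}
\opt(\phi)\le\E\opt(\phi,\mathbf v)+4\sqrt L\,q^{-1/4}.
\end{equation}
Given $\mathbf v$, choose $\alpha$ uniformly among the minimisers in the definition of $\opt(\phi,\mathbf v)$. Put $Z_i=(v_i,\alpha_i)$ and $W_t=(Z_1,\dots,Z_t)$. The sequence $Z_1,\dots,Z_q$ is exchangeable, that is, its law is invariant under permutations of the indices. In particular,
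\begin{equation}\label{eq:paircost}
\E\,\phi(Z_i,Z_j)=\E\opt(\phi,\mathbf v)\qquad\text{for all }i\ne j .
\end{equation}

Let $s=\lfloor\sqrt q\rfloor$, so that $\sqrt q/2\le s\le q/2$. Let $0\le t\le s$. The vertices $v_{t+1},\dots,v_q$ are independent of $v_1,\dots,v_t$, and $(\alpha_1,\dots,\alpha_t)$ has entropy at most $tL$. Using also subadditivity and exchangeability, we get
\[
(q-t)\log n-tL\le\Ent(v_{t+1},\dots,v_q\mid W_t)\le(q-t)\,\Ent(v_{t+1}\mid W_t).
\]
Therefore
\begin{equation}\label{eq:uniform}
\log n-\Ent(v_{t+1}\mid W_t)\le\frac{tL}{q-t}\le\frac{2L}{\sqrt q}\le L .
\end{equation}
Put $h_t=\Ent(Z_{t+1}\mid W_t)$. Then $h_0\le\log n+L$, and $h_s\ge\log n-L$ by \eqref{eq:uniform}. So we can fix $t<s$ with $h_t-h_{t+1}\le2L/s$. By exchangeability $h_t=\Ent(Z_{t+2}\mid W_t)$, so this difference is a conditional mutual information:
\begin{equation}\label{eq:independent}
\mathbf I(Z_{t+1};Z_{t+2}\mid W_t)=h_t-h_{t+1}\le\frac{4L}{\sqrt q}.
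\end{equation}

Condition on a value of $W_t$. Let $\pi$ be the conditional law of $(Z_{t+1},Z_{t+2})$. Its two marginals are equal; call them $\mu$. Write $\mu(v,\beta)=\rho(v)\kappa_v(\beta)$, where $\rho$ is a distribution on $V$ and each $\kappa_v$ is a distribution on $\Sigma$, chosen arbitrarily if $\rho(v)=0$. Define $\nu(v,\beta)=\kappa_v(\beta)/n$. Then $\dtv(\mu,\nu)$ equals the total variation distance between $\rho$ and the uniform distribution on $V$.

Choose labels $f(v)$ independently, with $f(v)$ distributed according to $\kappa_v$. Since $\phi$ vanishes when its two vertices coincide, the expected value of the expression minimised in $\opt(\phi)$ is $\int\phi\,d(\nu\otimes\nu)$. Thus
\begin{equation}\label{eq:round}
\opt(\phi)\le\int\phi\,d(\nu\otimes\nu)\le\int\phi\,d\pi+\dtv(\pi,\mu\otimes\mu)+2\,\dtv(\mu,\nu).
\end{equation}

Now average over $W_t$. The mean of $D(\pi\|\mu\otimes\mu)$ is the left side of \eqref{eq:independent}. The mean relative entropy of $\rho$ with respect to the uniform distribution is the left side of \eqref{eq:uniform}. By the inequalities of Pinsker and Jensen,
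\[
\E\,\dtv(\pi,\mu\otimes\mu)\le\sqrt{2L}\,q^{-1/4},\qquad \E\,\dtv(\mu,\nu)\le\sqrt L\,q^{-1/4}.
\]
By \eqref{eq:paircost}, the mean of $\int\phi\,d\pi$ is $\E\opt(\phi,\mathbf v)$. Since $\sqrt2+2<4$, averaging \eqref{eq:round} gives \eqref{eq:mean}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
Write $d=\ed(G)/n^2$ and $\hat d=\ed(G_q)/(q(q-1))$, and let $\mathbf v$ be the sample defining $G_q$.

\medskip\emph{Upper tail.} Let $H$ be a $C_4$-free graph on $V(G)$ that differs from $G$ in $\ed(G)$ pairs, and form $H_q$ from the same sample. It is a blow-up of $H$, so it is $C_4$-free. Let $g$ be the number of unordered pairs on which $G_q$ and $H_q$ differ, divided by $q(q-1)$. Then $\hat d\le g$ and $\E g=d$, and changing one $v_i$ changes $g$ by at most $1/q$. McDiarmid's inequality gives $\Pr[\hat d>d+\eps]\le e^{-2\eps^2q}$.

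\medskip\emph{Lower tail.} Let $k=\lceil(16/\eps)^2\rceil$. By Lemma \ref{lem:templates} and \eqref{eq:alphabet},
\[
\log|\cT_k|=O\big(\eps^{-12}\log(2/\eps)\big),\qquad \log|\Sigma(T)|=O(\eps^{-4})\quad\text{for }T\in\cT_k .
\]
So if $C$ is large enough, then $q\ge4$ and
\begin{equation}\label{eq:parameters}
|\cT_k|\le e^{\eps^2q/16},\qquad 4\sqrt{\log|\Sigma(T)|}\;q^{-1/4}\le\eps/2\quad\text{for }T\in\cT_k .
\end{equation}

For $T\in\cT_k$ define a cost function $\phi_T$ with $V=V(G)$ and $\Sigma=\Sigma(T)$ as follows. Put $\phi_T((u,\alpha),(v,\beta))=1$ if $u\ne v$ and the pair $u,v$ of $G$, with labels $\alpha,\beta$, breaks one of the rules (R1)--(R3), in either order. Otherwise put the cost equal to $0$. For any labelling of $V(G)$, changing the adjacency of all pairs that break a rule gives a graph that fits $T$, and such a graph is $C_4$-free. Hence $\opt(\phi_T)\ge2d$.

Apply Lemma \ref{lem:sampling} with $\eta=\eps/2$ to each $\phi_T$. By \eqref{eq:parameters} and a union bound, with probability at least $1-|\cT_k|e^{-\eps^2q/8}\ge1-e^{-\eps^2q/16}$ we have
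\begin{equation}\label{eq:allT}
\opt(\phi_T,\mathbf v)\ge2d-\eps\qquad\text{for every }T\in\cT_k .
\end{equation}

On the other hand, for every sample we can apply Theorem \ref{thm:structure} to a $C_4$-free graph closest to $G_q$. So $G_q$ can be made to fit some $T\in\cT_k$ by changing at most $\ed(G_q)+6q^2/\sqrt k$ pairs. Use the corresponding labels in the definition of $\opt(\phi_T,\mathbf v)$. A pair $i\ne j$ of cost $1$ has $v_i\ne v_j$ and breaks a rule in $G_q$, so it is one of the changed pairs. Since $q/(q-1)\le4/3$, this $T$ satisfies
\[
\opt(\phi_T,\mathbf v)\le\frac{2\big(\ed(G_q)+6q^2/\sqrt k\big)}{q(q-1)}\le2\hat d+\frac{16}{\sqrt k}\le2\hat d+\eps .
\]
Thus \eqref{eq:allT} implies $\hat d\ge d-\eps$. Adding the two tail probabilities completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\ed(G)\ge\eps n^2$. Let $M$ and $M_q$ be the numbers of four-element vertex sets that induce a $C_4$ in $G$ and in $G_q$, respectively. Apply Theorem \ref{thm:estimate} with $\eps/2$ in place of $\eps$. For a suitable $q=O(\eps^{-14}\log(2/\eps))$, with probability at least $2/3$ we have $\ed(G_q)\ge\eps q(q-1)/2$.

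Choosing one vertex from each induced $C_4$ of $G_q$ and deleting all edges at the chosen vertices leaves a $C_4$-free graph. So $\ed(G_q)\le(q-1)M_q$. Hence $M_q\ge\eps q/2$ with probability at least $2/3$.

Four indices induce a $C_4$ in $G_q$ exactly when the corresponding vertices of $G$ are distinct and induce a $C_4$, because a square with a repeated vertex satisfies the condition in \eqref{eq:square}. This proves the assertion about samples. It also gives
\[
\frac{\eps q}{3}\le\E M_q=\binom q4\frac{24M}{n^4}\le\frac{q^4M}{n^4}.
\]
Therefore
\[
M\ge\frac{\eps\,n^4}{3q^3}\ge\frac{c\,\eps^{43}}{\log^3(2/\eps)}\,n^4
\]
for an absolute constant $c>0$.
\end{proof}

We do not expect the exponent $43$ to be optimal, and determining the best exponent remains open.

\begin{thebibliography}{99}

\bibitem{Alon}
N. Alon, Testing subgraphs in large graphs, \emph{Random Structures Algorithms} 21 (2002), 359--370.

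\bibitem{AFKS}
N. Alon, E. Fischer, M. Krivelevich and M. Szegedy, Efficient testing of large graphs, \emph{Combinatorica} 20 (2000), 451--476.

\bibitem{AF}
N. Alon and J. Fox, Easily testable graph properties, \emph{Combin. Probab. Comput.} 24 (2015), 646--657.

\bibitem{AS}
N. Alon and A. Shapira, A characterization of easily testable induced subgraphs, \emph{Combin. Probab. Comput.} 15 (2006), 791--805.

\bibitem{BHHS}
B. Barak, M. Hardt, T. Holenstein and D. Steurer, Subsampling mathematical relaxations and average-case complexity, \emph{Proc. SODA} 2011; arXiv:0911.5526.

\bibitem{CF12}
D. Conlon and J. Fox, Bounds for graph regularity and removal lemmas, \emph{Geom. Funct. Anal.} 22 (2012), 1191--1256.

\bibitem{CF13}
D. Conlon and J. Fox, Graph removal lemmas, in \emph{Surveys in Combinatorics 2013}, Cambridge University Press; arXiv:1211.3487.

\bibitem{CT}
T. M. Cover and J. A. Thomas, \emph{Elements of Information Theory}, 2nd ed., Wiley, 2006.

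\bibitem{Farber}
M. Farber, On diameters and radii of bridged graphs, \emph{Discrete Math.} 73 (1989), 249--260.

\bibitem{FR}
N. Fiat and D. Ron, On efficient distance approximation for graph properties, \emph{Proc. SODA} 2021; arXiv:2001.01452.

\bibitem{GS}
L. Gishboliner and A. Shapira, Efficient removal without efficient regularity, \emph{Combinatorica} 39 (2019), 639--658; arXiv:1709.08159.

\bibitem{survey}
L. Gishboliner and A. Shapira, Polynomial property testing, \emph{Computer Science Review} 58 (2025), 100806; arXiv:2508.16878.

\bibitem{dV}
R. de Joannis de Verclos, Chordal graphs are easily testable, arXiv:1902.06135 (2019).

\bibitem{McD}
C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics 1989}, Cambridge University Press, 148--188.

\bibitem{RT}
P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, \emph{Proc. SODA} 2012.

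\bibitem{TE}
\emph{Testing implies distance estimation with polynomial loss}, preprint, arXiv:2611.04276 (2026).

\end{thebibliography}
\end{document}
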